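\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}

\title[Harmonic map heat flows into $CAT(1)$ spaces]{Existence and optimal partial regularity of harmonic map heat flows into $CAT(1)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathfrak e}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}

\begin{document}

\begin{abstract}
In 1964, Eells and Sampson showed that the harmonic map heat flow into a closed manifold of non-positive curvature stays smooth for all time. For a general closed target, Struwe and Chen--Struwe constructed in the 1980s global weak solutions which are smooth away from a set of parabolic codimension two. The first of these theories now has a counterpart for singular targets: Mayer and Jost constructed the flow into $CAT(0)$ spaces, and Zhang and Zhu recently proved its Lipschitz regularity.

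This paper gives the counterpart of the second. For every compact length space with curvature bounded above and every initial map of finite energy from a closed manifold, we construct a global weak solution. It is locally Lipschitz in space and time outside a closed set of locally finite codimension-two parabolic measure. We also show that this bound is optimal for the class of limit flows that we study, even for smooth targets: every compact nowhere dense subset of a flat codimension-two slice of space-time is the discontinuity set of a limit of smooth flows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\gs2$. For a closed manifold $X\subset\mathbb R^k$ with second fundamental form $A$, the harmonic map heat flow is the system
\begin{equation}\label{flow}
\partial_tu=\Delta u+A(u)(\nabla u,\nabla u),\qquad u|_{t=0}=u_0:M\to X.
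\end{equation}
Eells and Sampson \cite{ES64} solved it smoothly for all time when $X$ is non-positively curved. Without this hypothesis singularities do form, and the basic result is the following theorem. Here $\mathcal P^n$ is the $n$-dimensional Hausdorff measure of the parabolic distance, for which space-time has dimension $n+2$, and $\Sigma_t=\{x:(x,t)\in\Sigma\}$.

\begin{theorem}[Struwe \cite{Str85,Str88}, Chen--Struwe \cite{CS89}, Cheng \cite{Cheng91}]\label{thm-CS}
For every smooth $u_0$, the system \eqref{flow} has a global weak solution which is smooth outside a closed set $\Sigma$ of locally finite $\mathcal P^n$-measure. Moreover, $\mathcal H^{n-2}(\Sigma_t)<\infty$ for every $t>0$.
\end{theorem}

We study two questions. Does this theorem survive when the target is a singular space with only an upper curvature bound? And can the bound on the singular set be improved?

\subsection{Harmonic map heat flows into spaces with curvature bounded above}
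For maps into a metric space with distance $d$, let $e_u$ be the energy density of Korevaar and Schoen \cite{KS93}, and put
$$E[u]=\int_Me_u,\qquad D^2(u,v)=\int_Md^2(u,v),\qquad u^t=u(\cdot,t).$$
If the target is $CAT(0)$, then $E$ is convex. Mayer \cite{May98} and Jost \cite{Jost98} used this to construct the gradient flow of $E/2$, which is characterized by the Evolution Variational Inequality
\begin{equation}\label{EVI0}
\frac{\rm d}{{\rm d}t}D^2(u^t,v)+E[u^t]\ls E[v]\qquad\text{for all }v.
\end{equation}
Lin, Segatti, Sire and Wang \cite{LSSW26} approached this flow by elliptic regularization, and obtained the first results on its spatial Lipschitz regularity. The following theorem covers all $CAT(0)$ targets and both variables.

\begin{theorem}[Zhang--Zhu \cite{ZZ26}]\label{thm-ZZ}
The flow into a $CAT(0)$ space with bounded initial value of finite energy is locally Lipschitz on $M\times(0,\infty)$.
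\end{theorem}

Lin and Wang \cite{LW26} later gave a more elementary proof of Lipschitz regularity, and Han, Zhang and Zhu \cite{HZZ26} treated $RCD$ domains.

A $CAT(0)$ space is contractible. The natural singular targets for Theorem \ref{thm-CS} are instead the compact length spaces with curvature bounded above. They include all closed Riemannian manifolds, and each of them is a $CAT(1)$ space once its metric is multiplied by a large constant. Energy minimizers with such targets were studied in \cite{BFH18,BFH20}. For the flow, neither of the above constructions applies as it stands. The energy is not semi-convex, and there is no ambient Euclidean space in which to relax the constraint $u\in X$.

So let $(X,d_X)$ be a compact geodesic $CAT(1)$ space. We give it the chordal distance
$$d=2\sin\big(\tfrac12\min\{d_X,\pi\}\big),$$
and define $e_u$, $E$, $D$ and $W^{1,2}(M,X)$ by means of $d$. Note that $d/d_X\to1$ at small distances. We write $|\dot u|$ for the metric speed of $t\mapsto u^t$ with respect to $D$.

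\begin{defn}\label{def-weak}
A \emph{weak solution} of the harmonic map heat flow into $X$ is a curve $u^t\in W^{1,2}(M,X)$ of bounded energy, locally absolutely continuous for $D$ up to $t=0$, with $|\dot u|\in L^2_{\rm loc}$, such that for every $v\in W^{1,2}(M,X)$,
\begin{equation}\label{EVI1}
\frac{\rm d}{{\rm d}t}D^2(u^t,v)+E[u^t]\ls E[v]+\int_Me_{u^t}\,d^2(u^t,v)\qquad\text{for almost all }t.
\end{equation}
\end{defn}

The last term accounts for the curvature. If $X$ is a manifold, a weak solution satisfies \eqref{flow} in the sense of distributions. If $X$ is $CAT(0)$, it is the flow of Mayer and Jost (Proposition \ref{prop-consistent}).

\subsection{Main results on existence and regularity}
Our first theorem answers the first question. It requires no smallness of the energy or of the image.

\begin{theorem}\label{main1}
Let $X$ be a compact geodesic $CAT(1)$ space and let $u_0\in W^{1,2}(M,X)$. There are a weak solution $u$ on $M\times[0,\infty)$ with $u^0=u_0$, and a relatively closed set $\Sigma\subset M\times(0,\infty)$, with the following properties.
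\begin{itemize}
\item[(i)] $E[u^t]+2\int_0^t|\dot u|^2\ls E[u_0]$ for all $t$.
\item[(ii)] Outside $\Sigma$, the map $u$ is locally Lipschitz in both space and time. The set $\Sigma$ has locally finite $\mathcal P^n$-measure, and $\sup_{t\gs t_*}\mathcal H^{n-2}(\Sigma_t)<\infty$ for every $t_*>0$.
\item[(iii)] Every sequence $t_k\to\infty$ has a subsequence along which $u^{t_k}$ converges in $L^2$ to a time-independent weak solution. The limit is locally Lipschitz outside a closed set of finite $\mathcal H^{n-2}$-measure.
\item[(iv)] If $u_0$ is Lipschitz, then $T^*:=\inf\{t:\Sigma_t\ne\emptyset\}$ is positive. For $T<\infty$, the density $e_u$ is bounded on $M\times(0,T)$ if and only if $T<T^*$. Any weak solution on $[0,T]$ with initial value $u_0$ and bounded energy density coincides with $u$.
\item[(v)] If $u_0$ is Lipschitz and $X$ is locally $CAT(0)$, then $\Sigma=\emptyset$, the convergence in (iii) is uniform, and the limit is homotopic to $u_0$.
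\end{itemize}
\end{theorem}

When $n=2$, restarting the flow gives a weak solution with only finitely many singular times, as in \cite{Str85} (Corollary \ref{cor-2d}).

The solution is a limit of Ginzburg--Landau flows into the Euclidean cone over $X$. We prove (ii) for every such \emph{Ginzburg--Landau limit} of bounded energy (Definition \ref{def-limit} and Theorem \ref{thm-limit}). Our second theorem shows that this is optimal. Let $\TT=\mathbb R/2\pi\mathbb Z$, and write the flat torus as $\TT^n=\TT^2\times\TT^{n-2}$.

\begin{theorem}\label{main2}
Let $n\gs2$, and let $K\subset\TT^{n-2}\times(0,T)$ be a compact set with empty interior. There are a smooth $CAT(1)$ Riemannian metric on $X=\TT^{n+3}\times\mathbb S^2$ and smooth solutions $u_j:\TT^n\times[0,T]\to X$ of the harmonic map heat flow such that:
\begin{itemize}
\item[(i)] outside $\{0\}\times K$, the maps $u_j$ converge in $C^\infty_{\rm loc}$ to a map $u$;
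\item[(ii)] no representative of $u$ is continuous at any point of $\{0\}\times K$;
\item[(iii)] $u$ is the restriction to $[0,T]$ of a Ginzburg--Landau limit.
\end{itemize}
\end{theorem}

On $\{0\}\times\TT^{n-2}\times\mathbb R$, the measure $\mathcal P^n$ is a multiple of Lebesgue measure. Thus a limit of smooth flows with smoothly convergent initial values can be discontinuous on a set of \emph{positive} $\mathcal P^n$-measure. Taking $K=K_0\times\{t_0\}$, one also sees that for every non-empty closed $K_0\subset\TT^{n-2}$, the set $\{0\}\times K_0$ is the blow-up set of a classical solution at its first singular time.

The closest earlier result is due to Jiang, Li and Yu \cite{JLY26}. They disproved the codimension three conjecture by constructing stationary harmonic maps with singular sets of dimension $n-2$. Such sets are necessarily $\mathcal H^{n-2}$-null \cite{Bet93}. The idea of prescribing a closed singular set by a scale that vanishes to infinite order, and then correcting the metric, is due to Simon \cite{Sim23}; Tsiamis \cite{Tsi26} obtained the analogous result for mean curvature flow. Bubbles which collapse and then reappear were found in \cite{Top02,BDH02}.

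\subsection{Outline of the proofs and the organization of this paper}
The cone $Y$ over $X$ is $CAT(0)$, and $X$ is its unit sphere. The constraint can therefore be relaxed as Chen \cite{Che89} did for round spheres, and the relaxed energy is semi-convex. Its gradient flow is introduced in Sect.~2. For minimizing maps, the passage to the cone was used in \cite{BFH18}.

The first step, in Sect.~3, is to derive differential inequalities for this flow by the method of \cite[Sect.~3]{ZZ26}. The second step, in Sect.~4, is a Lipschitz estimate which depends only on a bound for the Lagrange multiplier. It rests on the comparison of a map with its translates, as in \cite{KS93,ZZ26}, which we carry out by doubling the variables.

The third step, in Sect.~5, is to extract the stress-energy identity from the variational inequality. This gives Struwe's monotonicity formula, and a small energy regularity theorem whose constants do not depend on $X$. In Sect.~6 we pass to the limit, following the scheme of \cite{Str88,CS89}, and show that \eqref{EVI1} holds across the singular set.

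Theorem \ref{main2} is proved in Sect.~7. We fix the map first and regard the equation as a \emph{linear} equation for the target metric. Its solution involves logarithms near the neck of the bubble. The point is to add one target coordinate which makes all these logarithms smooth functions on the target.

\begin{remark}
We do not claim uniqueness beyond $T^*$. In Theorem \ref{main2} the metric is only shown to be $C^\infty$, and the initial values of the approximating flows converge smoothly to $u^0$ but are not equal to it.
\end{remark}

\section{Preliminaries and notations}

The distance and the metric tensor of $M$ are $d_M$ and $g$. Volume elements are omitted, and $\iint$ denotes integration in space-time. For $z=(x,t)$ we put $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. This is a ball for the parabolic distance $\max\{d_M,|t-t'|^{1/2}\}$. In Sects.~2--6, the constants $C,c$ and the small radius $r_0\ls1$ depend only on $M$, unless stated otherwise.

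\subsection{Sobolev spaces of maps}
The following facts are in \cite[Chapter 1 and Sect.~2.3]{KS93} and \cite[Proposition 2.1]{ZZ26}. The last one also uses Kirchheim's theorem \cite{Kir94}.

\begin{proposition}\label{prop-KS}
Let $(Y,d)$ be a complete $CAT(0)$ space and $u\in W^{1,2}(M,Y)$.
\begin{enumerate}
\item As $r\to0$, the functions $c_nr^{-n-2}\int_{B_r(x)}d^2(u(x),u(\cdot))$ converge to $e_u$ almost everywhere and in $L^1$. For real functions $e_f=|\nabla f|^2$, and $|\nabla d(P,u)|^2\ls e_u$ for all $P\in Y$.
\item For continuous $\phi\gs0$, the integral $\int\phi e_u$ is lower semi-continuous in $L^2$. A sequence of maps of bounded energy into a compact set has an $L^2$-convergent subsequence.
\item There is an integrable non-negative symmetric tensor $\pi$ with trace $e_u$ and the following property. If $x_a$ is the flow of a smooth local vector field $V$, then $a^{-2}d^2(u(x),u(x_a))\to\pi(V,V)$ weakly as $a\to0$, with local integrals at most $C_VE[u]$.
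\item If $u$ is locally Lipschitz, on a domain of any dimension, then at almost every $z$, in coordinates,
$$d^2(u(z'),u(z''))=\pi_z(z'-z'',z'-z'')+o(|z'-z|^2+|z''-z|^2).$$
\end{enumerate}
\end{proposition}

\subsection{$CAT(0)$ spaces and cones}
We write $d_{PQ}=d(P,Q)$, and $[P,S]_a$ for the point at fraction $a$ of the geodesic from $P$ to $S$.

\begin{lemma}\label{lem-cat}
In a $CAT(0)$ space, for $a\in[0,1]$,
\begin{align}
d^2_{PS}+d^2_{QR}-d^2_{PR}-d^2_{QS}&\ls d^2_{PQ}+d^2_{RS},\label{quad}\\
a\,(d^2_{PS}-d^2_{QS})&\ls d^2(P,[P,S]_a)-d^2(Q,[P,S]_a)+d^2_{PQ}.\label{three}
\end{align}
If $u,v$ are bounded $W^{1,2}$ maps and $\phi:M\to[0,1]$ is Lipschitz, then
\begin{align}
\sqrt{e_{[u,v]_\phi}}&\ls\sqrt{(1-\phi)e_u+\phi e_v}+d(u,v)|\nabla\phi|,\label{interp1}\\
e_{[P,u]_\phi}&\ls\phi^2e_u+\big\langle\nabla\phi,\nabla(\phi\,d^2(P,u))\big\rangle.\label{interp2}
\end{align}
\end{lemma}

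\begin{proof}
For \eqref{quad} and \eqref{three}, see \cite[Lemma 2.3]{ZZ26}. Convexity of the distance and triangle comparison give, respectively,
\begin{align*}
d([P,S]_a,[Q,R]_b)&\ls\big((1-a)d^2_{PQ}+a\,d^2_{SR}\big)^{1/2}+|a-b|\,d_{QR},\\
d^2([P,Q]_a,[P,R]_b)&\ls ab\,d^2_{QR}+(a-b)(a\,d^2_{PQ}-b\,d^2_{PR}).
\end{align*}
Inserting these into Proposition \ref{prop-KS}(1), and using Minkowski's inequality in the first case and polarization in the second, we get \eqref{interp1} and \eqref{interp2}.
\end{proof}

From now on $Y$ is the Euclidean cone over $X$, with vertex $o$ and distance
$$d^2(ap,bq)=a^2+b^2-2ab\cos\min\{d_X(p,q),\pi\}.$$
It is $CAT(0)$ by Berestovskii's theorem \cite[II.3.14]{BH99}, and its closed balls are compact. Put $|P|=d(o,P)$. Then $(X,d)$ is the set $\{|P|=1\}$. A geodesic and the vertex span a flat triangle, possibly degenerate. Hence
\begin{align}
|[P,S]_a|^2&=(1-a)|P|^2+a|S|^2-a(1-a)d^2_{PS},\label{cone1}\\
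d^2(aQ,bR)&=ab\,d^2_{QR}+(a-b)(a|Q|^2-b|R|^2)\qquad(a,b\gs0).\label{cone2}
\end{align}
In particular, for every Lipschitz $\phi\gs0$ and bounded $u\in W^{1,2}(M,Y)$,
\begin{equation}\label{cone3}
e_{\phi u}=\phi^2e_u+\langle\nabla\phi,\nabla(\phi|u|^2)\rangle.
\end{equation}

\subsection{Ginzburg--Landau flows into the cone}
For $\ep>0$ and $u:M\to Y$, put
$$\lambda=\frac{1-|u|^2}{\ep^2},\qquad \ee=\frac12e_u+\frac{\ep^2}4\lambda^2,\qquad\EE(u)=\int_M\ee.$$
The function $|P|^4$ is convex. So by \eqref{cone1}, the functional $\EE$ is $(-\ep^{-2})$-convex and lower semi-continuous on the $CAT(0)$ space $L^2(M,Y)$.

Let $|u^0|\ls1$ and $\EE(u^0)\ls E_0$. By \cite{May98} and \cite[Theorems 2.4.15 and 4.0.4]{AGS08}, the iterated resolvents of $\EE$ converge to a curve $u^t$ in $L^2(M,Y)$ starting at $u^0$. This curve is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, and it satisfies
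\begin{gather}
\EE(u^t)+\int_0^t|\dot u|^2=\EE(u^0),\label{energy}\\
D^2(u^t,v)-D^2(u^{t-h},v)\ls2h\big(\EE(v)-\EE(u^t)\big)+\ep^{-2}\int_{t-h}^tD^2(u^s,v)\,{\rm d}s\label{EVIep}
\end{gather}
for all $v$ and $0<h<t$. We call it a \emph{Ginzburg--Landau flow}.

The radial retraction onto the unit ball of $Y$ is $1$-Lipschitz and does not increase $\EE$. By their uniqueness, the resolvents with step less than $\ep^2$ take values in this ball. Hence
$$|u|\ls1,\qquad0\ls\lambda\ls\ep^{-2}.$$

\begin{defn}\label{def-limit}
A \emph{Ginzburg--Landau limit} is a limit in $L^2(M,Y)$, locally uniform in $t\in[0,\infty)$, of Ginzburg--Landau flows $u_j$ with $\ep_j\to0$ and a common bound $E_0$.
\end{defn}

By \eqref{energy}, Proposition \ref{prop-KS}(2) and the Arzel\`a--Ascoli theorem, every such sequence $u_j$ has a convergent subsequence. The limit takes values in $X$, and by lower semi-continuity
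\begin{equation}\label{energy-limit}
\tfrac12E[u^t]+\int_0^t|\dot u|^2\ls E_0.
\end{equation}

\section{The subsolution property of distance functions}

In Sects.~3--5, $u$ is a Ginzburg--Landau flow and $e(x,t)=e_{u^t}(x)$. We abbreviate
$$N(u,v)=|u|^2-|v|^2+d^2(u,v).$$

\begin{lemma}\label{lem-first}
Let $t>0$, let $v\in W^{1,2}(M,Y)$ be bounded, and let $\phi\gs0$ be Lipschitz on $M$. With $u_\sigma=[u^t,v]_{\sigma\phi}$, we have
$$\limsup_{h\to0^+}\int_M\phi\,\frac{d^2(u^t,v)-d^2(u^{t-h},v)}h\ls\liminf_{\sigma\to0^+}\frac{E[u_\sigma]-E[u^t]}\sigma+\int_M\phi\lambda N(u^t,v).$$
\end{lemma}

\begin{proof}
Apply \eqref{three} with $P=u^t(x)$, $Q=u^{t-h}(x)$, $S=v(x)$ and $a=\sigma\phi(x)$. Integrate over $M$, and use \eqref{EVIep} with the competitor $u_\sigma$. Since $D^2(u^t,u^{t-h})=O(h^2)$, the left-hand side of the assertion is at most
$$\frac2\sigma\big(\EE(u_\sigma)-\EE(u^t)\big)+\frac{D^2(u^t,u_\sigma)}{\sigma\ep^2}.$$
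The last term is $O(\sigma)$. By \eqref{cone1}, the derivative of $(1-|u_\sigma|^2)^2/(2\ep^2)$ at $\sigma=0$ is $\phi\lambda N(u^t,v)$. Now let $\sigma\to0^+$.
\end{proof}

\begin{proposition}\label{prop-sub}
For every $P\in Y$, in the sense of distributions on $M\times(0,\infty)$,
\begin{align}
(\Delta-\partial_t)d^2(P,u)&\gs2e-\lambda N(u,P),\label{sub}\\
(\Delta-\partial_t)|u|^2&=2e-2\lambda|u|^2.\label{radial}
\end{align}
Moreover, for $v$ and $\phi$ as in Lemma \ref{lem-first} and every $t>0$,
\begin{equation}\label{local}
\begin{split}
\limsup_{h\to0^+}\int_M\phi\,&\frac{d^2(u^t,v)-d^2(u^{t-h},v)}h+\int_M\phi\,(e-e_v)\\
&\ls\int_M\phi\lambda N(u^t,v)+2\int_Md(u^t,v)\sqrt e\,|\nabla\phi|.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{local} follows from Lemma \ref{lem-first} and \eqref{interp1}.

The curve $t\mapsto d^2(P,u^t)$ is locally Lipschitz in $L^2(M)$, hence differentiable for almost all $t$. For $v\equiv P$ we have $u_\sigma=[P,u^t]_{1-\sigma\phi}$. By \eqref{interp2}, the lower limit in Lemma \ref{lem-first} is at most $-\int(2\phi e+\langle\nabla\phi,\nabla d^2(P,u)\rangle)$. This proves \eqref{sub}. The case $P=o$ is one half of \eqref{radial}.

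For the other half take $v=2u^t$. Then $u_\sigma=(1+\sigma\phi)u^t$ and $N(u^t,v)=-2|u^t|^2$. By \eqref{cone2},
$$d^2(u^t,v)-d^2(u^{t-h},v)=|u^{t-h}|^2-|u^t|^2-2d^2(u^t,u^{t-h}).$$
So Lemma \ref{lem-first} and \eqref{cone3} give, for almost all $t$,
$$-\int_M\phi\,\partial_t|u|^2\ls\int_M\big(2\phi e+\langle\nabla\phi,\nabla|u|^2\rangle-2\phi\lambda|u|^2\big),$$
as required.
\end{proof}

\section{Lipschitz continuity in space-time}

We need the mean value inequality for subsolutions which are merely integrable.

\begin{lemma}\label{lem-mean}
Let $r\ls r_0$, and let $0\ls f\in L^1(Q_{3r/4}(z))$ satisfy
$$-\iint f\,(\Delta+\partial_t)\phi\ls A\iint f\,(r^{-2}\phi+r^{-1}|\nabla\phi|)$$
for all $0\ls\phi\in C^\infty_c(Q_{3r/4}(z))$. Then $f\ls C_Ar^{-n-2}\iint_{Q_{3r/4}(z)}f$ almost everywhere on $Q_{r/2}(z)$. The same is true if all cylinders are intersected with $\{t<T\}$.
\end{lemma}

\begin{proof}
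Choose $n+4$ concentric cylinders with radii equally spaced from $3r/4$ to $r/2$. Let $\chi$ be a standard cut-off function between two consecutive ones. Given a test function $\psi\gs0$, let $\phi$ solve $(\Delta+\partial_t)\phi=-\psi$ on $M\times\mathbb R$ and vanish for large $t$. Test the hypothesis with $\chi\phi$, and express $\phi$ through the heat kernel. The Gaussian bounds for the heat kernel and its gradient give, since $\psi$ is arbitrary,
$$(\chi f)(x,t)\ls\frac{C_A}r\iint_{{\rm supp}\chi\cap\{s<t\}}(t-s)^{-\frac{n+1}2}e^{-\frac{d_M^2(x,y)}{5(t-s)}}f(y,s)$$
almost everywhere. This kernel is locally in $L^q$ for $q=\frac{n+3}{n+2}$. By Young's inequality, each passage to a smaller cylinder lowers the reciprocal of the integrability exponent of $f$ by $\frac1{n+3}$, with a scale-invariant bound. After $n+3$ steps we reach $L^\infty$. Only earlier times are used, which proves the last assertion.
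\end{proof}

\begin{theorem}\label{thm-lip}
Let $r\ls r_0$ and $Q_r=Q_r(z)\Subset M\times(0,\infty)$. Suppose that $\lambda\ls r^{-2}$ on $Q_r$. Then $u$ is Lipschitz on $Q_{r/2}$, and there
\begin{align}
e&\ls Cr^{-n-2}\iint_{Q_r}e,\label{lipx}\\
d^2(u(x,t),u(x,t'))&\ls CE_0\,r^{-n-2}|t-t'|^2.\label{lipt}
\end{align}
In particular, since $\lambda\ls\ep^{-2}$, the map $u$ is locally Lipschitz on $M\times(0,\infty)$.
\end{theorem}

\begin{proof}
(i) \emph{Doubling the variables.} Put $F=d^2(u(x,t),u(y,t'))$ on $Q_r\times Q_r$, and let a prime denote evaluation at $(y,t')$. Apply \eqref{sub} in each group of variables and add. As $(\lambda-\lambda')(|u|^2-|u'|^2)\ls0$, we obtain
$$(\Delta_x+\Delta_y-\partial_t-\partial_{t'})F\gs2e+2e'-(\lambda+\lambda')F.$$

Work in a coordinate chart with an orthonormal frame $V_1,\dots,V_n$, and write $\Delta=\sum_kV_k^2+V_0$. Let $x_a$ be the flow of $V_k$. Apply \eqref{quad} to $P=u(x,t)$, $Q=u(x_a,t)$, $R=u(y,t')$ and $S=u(y_a,t')$, divide by $a^2$, and let $a\to0$. Proposition \ref{prop-KS}(3) gives
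$$V_k^xV_k^yF\gs-\pi(V_k,V_k)-\pi'(V_k,V_k)$$
in the sense of distributions. Adding twice the sum of these inequalities cancels the energy terms:
\begin{equation}\label{double}
\Big(\sum_{k=1}^n(V_k^x+V_k^y)^2+V_0^x+V_0^y-\partial_t-\partial_{t'}\Big)F\gs-2r^{-2}F.
\end{equation}
This operator is tangent to the slices $t'=t+s$, and the restriction of $F$ depends continuously on $s$ in $L^1$. Hence \eqref{double} holds on every slice.

Now substitute $y=x+a\xi$. In the variables $(x,\xi)$, the field $V^x+V^y$ becomes
$$V(x)\cdot\partial_x+a^{-1}\big(V(x+a\xi)-V(x)\big)\cdot\partial_\xi.$$
As $a\to0$, it converges smoothly to $\hat V=V\cdot\partial_x+(DV\,\xi)\cdot\partial_\xi$. Put $\hat L=\sum_k\hat V_k^2+\hat V_0$.

(ii) \emph{The time variable.} For $0<s<r^2/4$, the function $F$ converges in $L^1_{\rm loc}$ to $F_s=d^2(u(x,t),u(x,t+s))$, which is independent of $\xi$. Thus $(\Delta-\partial_t)F_s\gs-2r^{-2}F_s$ on $Q_{3r/4}$. By \eqref{energy}, $\iint F_s\ls E_0s^2$. So Lemma \ref{lem-mean} gives $F_s\ls CE_0r^{-n-2}s^2$ almost everywhere on $Q_{r/2}$.

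(iii) \emph{The space variables.} For $s=0$, Proposition \ref{prop-KS}(3) shows that $a^{-2}F$ converges in distributions to $q=\pi(\xi,\xi)$. Hence $(\hat L-\partial_t)q\gs-2r^{-2}q$.

Fix a non-zero radial $0\ls\eta\in C_c^\infty(\mathbb R^n)$, and put $f=\int q\,\eta\,{\rm d}\xi$. Then $ce\ls f\ls Ce$, and $q\ls Ce$ on the support of $\eta$. For $\phi=\phi(x,t)\gs0$, the formal adjoint of $\hat L$ satisfies
$$|\hat L^*(\phi\eta)-\eta\Delta\phi|\ls C(\phi+|\nabla\phi|)\mathbf 1_{{\rm supp}\,\eta}.$$
Testing with $\phi\eta$, we see that $f$ satisfies the hypothesis of Lemma \ref{lem-mean}. This proves \eqref{lipx}.

Finally, (ii) and (iii) bound the weak derivatives of $d(P,u)$ on $Q_{r/2}$, uniformly in $P$. Letting $P$ run through a countable dense set gives a Lipschitz representative of $u$ which satisfies \eqref{lipt}.
\end{proof}

\section{Monotonicity formula and small energy regularity}

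By Theorem \ref{thm-lip}, the tensor $\pi$ is now defined and locally bounded on space-time. Let $V_1,\dots,V_n$ be a local orthonormal frame of $M$.

\begin{lemma}\label{lem-stress}
For every smooth vector field $Z$ with compact support in $M\times(0,\infty)$,
\begin{equation}\label{stress}
\iint\Big(\pi(Z,\partial_t)+\sum_k\pi(\nabla_{V_k}Z,V_k)-\ee\,{\rm div}Z\Big)=0,
\end{equation}
where $\nabla$ and ${\rm div}$ refer to the product metric of $M\times\mathbb R$.
\end{lemma}

\begin{proof}
Let $Z$ be supported in $M\times(a,b)$ with $a>0$, let $F_h$ be its flow, and put $v_h=u\circ F_h$. Apply \eqref{EVIep} with $v=v_h^t$. The last term there is $O(h^3)$, because $u$ is locally Lipschitz. Integrate over $t\in(a,b)$ and divide by $2h^2$.

By Proposition \ref{prop-KS}(4) and dominated convergence, the left-hand side tends to
$$\frac12\iint_{M\times(a,b)}\big(\pi(Z,Z)-\pi(Z+\partial_t,Z+\partial_t)\big).$$
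The tensor of $v_h$ is $F_h^*\pi$. After the change of variables $F_h$, the integral $\int_a^b\EE(v_h^t)\,{\rm d}t$ is seen to be smooth in $h$, with derivative $\iint(\sum_k\pi(\nabla_{V_k}Z,V_k)-\ee\,{\rm div}Z)$ at $h=0$.

Hence the left-hand side of \eqref{stress} is at least $-\frac12\iint_{M\times(a,b)}\pi(\partial_t,\partial_t)$. This bound holds for every real multiple of $Z$, so \eqref{stress} follows.
\end{proof}

Fix a smooth function $\psi$ with $0\ls\psi'\ls1$, equal to the identity near $0$ and constant on $[r_0,\infty)$. For $z=(x_0,t_0)$ put $f=\frac14\psi^2(d_M(x_0,\cdot))$. Then
$$c\,d_M^2(x_0,\cdot)\ls f\ls\tfrac14d_M^2(x_0,\cdot),\qquad|\nabla f|^2\ls f,\qquad|\nabla^2f-\tfrac12g|\ls Cf.$$
With $\tau=t_0-t$, define
$$G_z=\tau^{-n/2}\exp(-f/\tau),\qquad\Phi_z(\tau)=\tau\int_{M\times\{t_0-\tau\}}\ee\,G_z.$$

\begin{proposition}\label{prop-mono}
If $0<\tau_1\ls\tau_2\ls\min\{1,t_0\}$, then $\Phi_z(\tau_1)\ls C\big(\Phi_z(\tau_2)+E_0\tau_2\big)$.
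\end{proposition}

\begin{proof}
Write $G=G_z$ and $W=\partial_t+\nabla\log G$. For a test function $\eta(t)\gs0$, take $Z=\eta\tau GW$ in \eqref{stress}. This gives
$$\int\eta'\Phi_z\,{\rm d}t=\iint\eta G\Big(\tau\pi(W,W)-\langle\pi,\nabla^2f\rangle+\ee-\ee\,\frac{\tau(\partial_t+\Delta)G}G\Big).$$
Here $\langle\pi,\nabla^2f\rangle\ls(1+Cf)\,\ee$, and
$$\frac{\tau(\partial_t+\Delta)G}G=\frac n2-\Delta f+\frac{|\nabla f|^2-f}\tau\ls Cf.$$
Also $fG\ls\sqrt\tau\,G+C$, since $G$ is bounded where $f\gs\sqrt\tau$. Therefore, in the sense of distributions,
$$\frac{\rm d}{{\rm d}t}\Phi_z\ls C\int_Mf\,\ee\,G\ls C\tau^{-1/2}\Phi_z+CE_0.$$
The measures $\ee(\cdot,t)$ are lower semi-continuous in $t\in[0,\infty)$, and their total mass is continuous by \eqref{energy}. So they are weakly continuous, and $\Phi_z$ is continuous on $(0,t_0]$. Gronwall's inequality concludes the proof.
\end{proof}

Directly from the definition, for $t\gs s^2$,
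\begin{equation}\label{cyl}
s^{-n}\iint_{Q_s(x,t)}\ee\ls C\sup_{s^2\ls\tau\ls3s^2}\Phi_{(x,t+2s^2)}(\tau).
\end{equation}

\begin{theorem}\label{thm-eps}
There is $\eta_0=\eta_0(M)>0$ with the following property. Let $r\ls r_0$ and $Q_r(z_0)\Subset M\times(0,\infty)$. If $\iint_{Q_s(z)}\ee\ls\eta_0s^n$ whenever $Q_s(z)\subset Q_r(z_0)$, then $e+\lambda\ls4r^{-2}$ almost everywhere on $Q_{r/2}(z_0)$.
\end{theorem}

\begin{proof}
We first claim that if $e+\lambda\ls s^{-2}$ on a cylinder $Q_s(z)\subset Q_r(z_0)$, then $e+\lambda\ls\frac18s^{-2}$ on $Q_{s/4}(z)$.

By \eqref{lipx}, $e\ls C\eta_0s^{-2}$ on $Q_{s/2}(z)$. There \eqref{radial} reads
\begin{equation}\label{lambda}
\ep^2(\partial_t-\Delta)\lambda+2|u|^2\lambda=2e\ls C\eta_0s^{-2}.
\end{equation}
Fix $(x',t')\in Q_{s/4}(z)$ and $\theta\in(0,\frac12)$.

If $\ep\ls\theta s$, then $2|u|^2=2-2\ep^2\lambda\gs1$. On $B_{s/4}(x')\times(t'-s^2/16,t']$, compare $\lambda$ with
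$$C_1(\eta_0+\theta^2)s^{-2}+16s^{-4}\big(d_M^2(x,x')+t'-t\big),$$
using the operator $\ep^2(\partial_t-\Delta)+1$. For $C_1=C_1(M)$ large, the weak maximum principle gives $\lambda(x',t')\ls C_1(\eta_0+\theta^2)s^{-2}$.

If $\ep>\theta s$, then $(\partial_t-\Delta)\lambda\ls C\eta_0\theta^{-2}s^{-4}$ by \eqref{lambda}, and $\iint_{Q_s(z)}\lambda^2\ls4\eta_0\theta^{-2}s^{n-2}$. The local maximum estimate gives $\lambda(x',t')\ls C(\sqrt{\eta_0}/\theta+\eta_0/\theta^2)s^{-2}$.

Choosing first $\theta$ and then $\eta_0$ small proves the claim.

We finish with Schoen's scaling argument \cite{Sch84}. The number
$$S=\sup_{0<\sigma<r}(r-\sigma)^2\,\|e+\lambda\|_{L^\infty(Q_\sigma(z_0))}$$
is finite by Theorem \ref{thm-lip}. Suppose $S\gs1$. Given $\sigma<r$ and $z\in Q_\sigma(z_0)$, put $s=(r-\sigma)/(2\sqrt S)$. Then $Q_s(z)\subset Q_{(r+\sigma)/2}(z_0)$, so $e+\lambda\ls s^{-2}$ on $Q_s(z)$. The claim now yields $S\ls S/2$, which is absurd. Hence $S<1$.
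\end{proof}

\section{Existence and partial regularity}

\subsection{Ginzburg--Landau limits}

\begin{theorem}\label{thm-limit}
Every Ginzburg--Landau limit $u$ is a weak solution, and it satisfies Theorem \ref{main1}(ii) for some relatively closed set $\Sigma\subset M\times(0,\infty)$.
\end{theorem}

\begin{proof}
Let $u_j\to u$ as in Definition \ref{def-limit}, and attach the index $j$ to all quantities associated with $u_j$. After passing to a subsequence, $\ee_j$ converges weakly to a measure $\nu$ on space-time, with $\nu(M\times J)\ls E_0|J|$ for all intervals $J$.

(i) \emph{The regular set.} For $z=(x,t)$ and $2r^2<\min\{t,1\}$, put
$$J_r(t)=(t-2r^2,t-r^2),\qquad\Psi(z,r)=\int_{M\times J_r(t)}G_z\,{\rm d}\nu.$$
This is the limit of $\int_{r^2}^{2r^2}\Phi_{j,z}(\tau)\,{\rm d}\tau/\tau$. For fixed $r$ these functions of $z$ are equi-Lipschitz, so they converge locally uniformly. For a small $\eta_1=\eta_1(M)$, define the open set
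$$\mathcal U=\{z:\Psi(z,r)+E_0r^2<\eta_1\text{ for some }r\},$$
and let $\Sigma$ be its complement in $M\times(0,\infty)$.

Let $z\in\mathcal U$. Proposition \ref{prop-mono} gives $\Phi_{j,z'}(\tau)\ls C\eta_1$ for all $z'$ near $z$, all $\tau\ls r^2$ and all large $j$. By \eqref{cyl}, Theorem \ref{thm-eps} applies on a fixed cylinder around $z$ if $\eta_1$ is small. With Theorem \ref{thm-lip}, we conclude that on compact subsets of $\mathcal U$ the multipliers $\lambda_j$ are uniformly bounded and the maps $u_j$ are uniformly Lipschitz. So $u$ is locally Lipschitz on $\mathcal U$.

(ii) \emph{The size of $\Sigma$.} Fix $t_*>0$. Proposition \ref{prop-mono}, with $\tau_2=\min\{1,t_*\}$, gives
$$\int_{B_s(x)}\ee_j(\cdot,t)\ls\Lambda s^{n-2}\qquad\text{for all }t\gs t_*\text{ and }s>0,$$
where $\Lambda=\Lambda(M,E_0,t_*)$. Let $(x,t)\in\Sigma$ with $t\gs2t_*$, and let $r$ be small. Then $\Psi\gs\eta_1/2$. By a dyadic decomposition, the complement of $B_{Ar}(x)$ contributes at most $C\Lambda\sum_{k\gs0}(2^kA)^{n-2}\exp(-c4^kA^2)$ to $\Psi$. For $A=A(M,\Lambda)\gs2$ large, this is less than $\eta_1/4$. Since $G_z\ls r^{-n}$ on $M\times J_r(t)$, we get
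\begin{equation}\label{lower}
\nu\big(B_{Ar}(x)\times J_r(t)\big)\gs\tfrac14\eta_1r^n.
\end{equation}

Consequently, there are at most $4\eta_1^{-1}E_0r^{2-n}$ disjoint balls $B_{Ar}$ with centers in $\Sigma_t$. Likewise, there are at most $4\eta_1^{-1}E_0Tr^{-n}$ disjoint cylinders $Q_{Ar}$ with centers in $\Sigma\cap\{2t_*\ls t\ls T\}$. This proves both measure bounds. It also shows that the parabolic distance $\varrho$ to $\Sigma$ satisfies, for every compact $J\subset(0,\infty)$,
\begin{equation}\label{tube}
{\rm vol}\big(\{\varrho<s\}\cap(M\times J)\big)=O(s^2).
\end{equation}

(iii) \emph{The multiplier.} Let $\phi\gs0$ be Lipschitz with compact support in $\mathcal U$. Apply \eqref{local} to $u_j$, with $v=u^t$ and the weight $\phi(\cdot,t)$. For almost all $t$, the first term is bounded in absolute value by $2\|\phi\|_\infty|\dot u_j|D(u_j^t,u^t)$. Integrating in $t$ and using (i), we get $\limsup_j\iint\phi e_j\ls\iint\phi e_u$.

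By lower semi-continuity, $e_j\to e_u$ weakly-$*$ in $L^\infty_{\rm loc}(\mathcal U)$. Since $|u_j|\to1$ locally uniformly on $\mathcal U$, \eqref{radial} shows that $\lambda_j\to e_u$ in the same sense. Moreover $\ep_j^2\lambda_j^2\to0$ there, so
\begin{equation}\label{nodefect}
\nu=\tfrac12e_u\quad\text{on }\mathcal U.
\end{equation}

(iv) \emph{The variational inequality.} Fix $v\in W^{1,2}(M,X)$. By \eqref{energy}, $\partial_td^2(u_j,v)$ is bounded in $L^2$ of space-time, so it converges weakly to $\partial_td^2(u,v)$. Integrate \eqref{local} in $t$ and let $j\to\infty$. For $\phi$ as in (iii) with support in $M\times J$, we obtain
\begin{equation}\label{almost}
\iint\phi\,\big(\partial_td^2(u,v)+e_u-e_v-e_u\,d^2(u,v)\big)\ls4\sqrt{2E_0|J|}\;\|\nabla\phi\|_{L^2}.
\end{equation}
Take $\phi=\eta(t)\phi_r$, where $0\ls\eta\in C_c^\infty(0,\infty)$ and $\phi_r$ is the truncation to $[0,1]$ of $\log(\varrho/r^2)/\log(1/r)$. (If $\Sigma=\emptyset$, take $\phi_r=1$.) As $r\to0$, we have $\phi_r\to1$ almost everywhere. Summing \eqref{tube} over dyadic scales gives $\|\nabla\phi\|^2_{L^2}=O(1/|\log r|)$. The bracket in \eqref{almost} is integrable, so \eqref{EVI1} follows.
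\end{proof}

\subsection{Comparison with the known notions of solution}

\begin{proposition}\label{prop-consistent}
Let $u$ be a weak solution.
\begin{enumerate}
\item If $X$ is a smooth manifold, then $u$ solves \eqref{flow} in the sense of distributions.
\item If $X$ is $CAT(0)$, then $u$ satisfies \eqref{EVI0} for the distance $d_X$.
\item Let $X$ be locally $CAT(0)$, and let $u$ be locally Lipschitz on $M\times(0,T)$. If $\tilde u$ is a lift of $u|_{B_{r_0}(x)\times(0,T)}$ to the universal cover $\tilde X$, then $(\Delta-\partial_t)d^2_{\tilde X}(P,\tilde u)\gs2e_u$ for all $P\in\tilde X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t$ be a Lebesgue point of $s\mapsto e_{u^s}\in L^1(M)$ at which $|\dot u|$ exists. Integrating \eqref{EVI1} over $(t-h,t)$, we get for all $v$ simultaneously
\begin{equation}\label{pointwise}
\limsup_{h\to0^+}\frac{D^2(u^t,v)-D^2(u^{t-h},v)}h\ls E[v]-E[u^t]+\int_Me_{u^t}d^2(u^t,v).
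\end{equation}
We apply this to maps $v_\sigma$ at uniform distance $O(\sigma)$ from $u^t$. The last term is then $O(\sigma^2)$.

(1) We may assume that $u$ is differentiable at $t$ in $L^2(M,\mathbb R^k)$. Let $v_\sigma$ be the nearest point projection of $u^t+\sigma\psi$ to $X$, where $\psi\in C^\infty(M,\mathbb R^k)$. As $d^2$ is smooth near the diagonal, the left-hand side of \eqref{pointwise} equals $-2\sigma\int\langle\partial_tu,\psi\rangle+O(\sigma^2)$. Both signs of $\sigma$ are allowed, and the first variation of $E$ gives \eqref{flow}.

(2) Let $v_\sigma=[u^t,v]_\sigma$, taken along the geodesics of $X$. The function $d^2-d_X^2$ is a function of $d_X$ with derivative $O(d_X^3)$. So replacing $d$ by $d_X$ changes the left-hand side of \eqref{pointwise} by $O(\sigma^3)$. Now use \eqref{three} in $X$ and the inequality $E[v_\sigma]-E[u^t]\ls\sigma(E[v]-E[u^t])$, divide by $\sigma$, and let $\sigma\to0^+$.

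(3) Let $\phi\gs0$ be Lipschitz with compact support in $B_{r_0}(x)$. Let $v_\sigma$ be the projection of $[\tilde u^t,P]_{\sigma\phi}$ on this ball, and $u^t$ elsewhere. For small $\sigma$ and $h$, the distances in \eqref{pointwise} can be measured in the $CAT(0)$ space $\tilde X$. Argue as in (2), using \eqref{interp2} in $\tilde X$ to estimate $E[v_\sigma]$.
\end{proof}

\subsection{The initial value problem}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u$ be a limit of Ginzburg--Landau flows $u_j$ with $u_j^0=u_0$, so that $E_0=E[u_0]/2$. Let $\Sigma$ be as in the proof of Theorem \ref{thm-limit}. That theorem and \eqref{energy-limit} give (i) and (ii).

(iii) Choose $j_k\to\infty$ such that $D(u_{j_k}^t,u^t)\ls1/k$ for $t\ls t_k+k$. A subsequence of the flows $u_{j_k}(\cdot,t_k+\cdot)$ converges to a Ginzburg--Landau limit. This limit is independent of time, because $\int_{t_k}^\infty|\dot u|^2\to0$. Apply Theorem \ref{thm-limit} to it.

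(iv) Let $e_{u_0}\ls L$. For $z=(x,t)$ with $t\ls1$ we have $\Phi_{j,z}(t)\ls CLt$. By Proposition \ref{prop-mono}, $\Phi_{j,z}(\tau)\ls CLt$ for all $\tau\ls t$. For small $t$ and $r=\sqrt t/2$, this shows that $z\in\mathcal U$. By \eqref{cyl} it also shows that $\iint_{Q_s}\ee_j\ls CLt\,s^n$ for all $Q_s\subset Q_r(z)$. Theorem \ref{thm-eps} and \eqref{lipx} then give $e_j\ls CL$ near $z$. Thus $T^*>0$, and $e_u$ is bounded on $M\times(0,T)$ for every $T<T^*$.

Suppose that $T^*<\infty$ and that $e_u$ is bounded on $M\times(0,T^*)$. By \eqref{nodefect}, $\Psi((x,T^*),r)=O(r^2)$ for all $x$. So $\Sigma_{T^*}=\emptyset$, which contradicts the closedness of $\Sigma$.

Let $v$ be another weak solution with $v^0=u_0$ and bounded energy density on $[0,T]$. Put $F(t,t')=D^2(u^t,v^{t'})$. Adding the two inequalities \eqref{EVI1} gives
$$(\partial_t+\partial_{t'})F\ls(\sup e_u+\sup e_v)\,F\qquad\text{on }(0,T')^2,$$
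for every $T'<\min\{T,T^*\}$, the suprema being taken over $M\times(0,T')$. Since $F$ is continuous and $F(0,0)=0$, we get $u=v$ up to time $\min\{T,T^*\}$. By the previous paragraph, this forces $T<T^*$.

(v) The proof of \eqref{lipx} is local. When $\lambda=0$, it uses only \eqref{sub} and the $CAT(0)$ property of the target, and it applies to cylinders intersected with $\{t<T^*\}$. By Proposition \ref{prop-consistent}(3), it applies to the local lifts of $u$. Hence $e_u\ls C(M,t_*)E_0$ for $t_*\ls t<T^*$. By (iv), $T^*=\infty$, and the maps $u^t$, $t\gs0$, are uniformly Lipschitz. So $u$ is a homotopy, and the convergence in (iii) is uniform. Uniformly close maps into $X$ are homotopic along geodesics.
\end{proof}

\begin{corollary}\label{cor-2d}
If $n=2$, every $u_0\in W^{1,2}(M,X)$ is the initial value of a global weak solution which is locally Lipschitz on $M\times(0,\infty)$ outside at most $CE[u_0]$ time slices.
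\end{corollary}

\begin{proof}
For $z=(x,t)$ we now have $\Phi_{j,z}(t)=\frac12\int e_{u_0}\exp(-f/t)$, which tends to $0$ uniformly in $x$ as $t\to0$. As above, $T^*>0$. If $T^*<\infty$, pick $x\in\Sigma_{T^*}$. By \eqref{lower} and \eqref{nodefect}, there are times $t_r\in J_r(T^*)$ with $\int_{B_{Ar}(x)}e_{u^{t_r}}\gs\eta_1/2$. Letting $r\to0$, lower semi-continuity gives $E[u^{T^*}]\ls E[u_0]-\eta_1/2$. Restart from $u^{T^*}$. This can happen at most $2E[u_0]/\eta_1$ times.
\end{proof}

\section{Flows with prescribed singular sets}

In this section we prove Theorem \ref{main2}. The notations are independent of those above.

\subsection{The model map}
Write $x=(w,x')\in\TT^2\times\TT^{n-2}$, where $w$ is a complex coordinate near $0$. Let $t\in I=[-1,T+1]$, and put
$$L=\Delta-\partial_t=\Delta_w+L'.$$
We introduce two parameters $p=(s,\sigma)\in[-1,1]^2$, and set
$$y=(x',t,p),\qquad K'=\{\sigma=0\}\cup\{(x',t)\in K,\ s=0\}.$$
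Let $\delta(y)\ls1$ be a regularized distance to $K'$ \cite[Chapter VI]{Ste70}. It is smooth off $K'$, comparable to the distance, and satisfies $|\partial^\gamma\delta|\ls C_\gamma\delta^{1-|\gamma|}$. For $y\notin K'$ put
$$\beta=e^{-1/\delta},\qquad\ell=\beta^3,\qquad\rho=\big(r^2(w)+\ell^2\big)^{1/2}.$$
Here $r^2$ is smooth on $\TT^2$, positive off $0$, and equal to $|w|^2$ for $|w|\ls2$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

On $\mathbb S^2=\mathbb C\cup\{\infty\}$ we use the coordinates $\zeta$ and $\xi=1/\zeta$. The $\mathbb S^2$-component of our map is
$$\zeta^*(w,y)=\chi(|w|)\,\ell/w.$$
This is a bubble of size $\ell$: we have $\xi=w/\ell$ for $|w|\ls1$. For a function $a(w,y,\zeta)$, we write $a^*$ for its value at $\zeta=\zeta^*$.

We need four classes of smooth functions, all defined for $y\notin K'$. In each estimate, the exponent $A$ may depend on all the indices.
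\begin{itemize}
\item A function of $y$, and of further variables in a compact set, is \emph{tempered} if each of its derivatives is $O(\delta^{-A})$. For example, $\log\ell$ is tempered. A function of the form $\beta\cdot(\text{tempered})$ is called \emph{small}. It extends by zero to a smooth function across $K'$.
\item $\cC$ consists of the tempered functions $g(\xi,y)$ supported in $\{|\xi|\ls1\}$.
\item $\cA_k$ consists of the tempered functions $a(w,y,\zeta)$, with $\zeta\in\mathbb S^2$, such that $\partial_w^\alpha\partial_{y,\zeta}^\gamma a=O(\delta^{-A}\rho^{k-|\alpha|})$.
\item A function of $(w,y)$ is \emph{negligible} if each of its derivatives is $O(\beta\delta^{-A}\rho^k)$ for every $k$. We write $\equiv$ for equality modulo negligible terms.
\end{itemize}

As a map into $\mathbb S^2\subset\mathbb R^3$, $\zeta^*$ is homogeneous of degree zero in $(w,\ell)$ for $|w|\ls1$. So its derivatives of order $l$ are $O(\rho^{-l})$. The chain rule gives the following two facts for $a\in\cA_k$.
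\begin{itemize}
\item[(a)] The derivatives of order $l$ of $a^*$ and of $a^*\log\rho$ are $O(\delta^{-A}\rho^{k-l})$.
\item[(b)] On $\{|w|\ls2\ell\}$, both functions are $\ell^k$ times a tempered function of $(\xi,y)$.
\end{itemize}

Choose $\Gamma_j(w)=|w|^{2j}(c_j\log|w|+c_j')$ with $\Gamma_0=\frac1{2\pi}\log|w|$ and $\Delta\Gamma_j=\Gamma_{j-1}$.

\begin{lemma}\label{lem-linear}
Let $g\in\cC$, and put
$$m=\frac1{2\pi}\int g\,{\rm d}\xi,\qquad a_0=\Gamma_0*g-\frac m2\log(1+|\xi|^2).$$
Let $q\gs0$ be an integer, and assume that $q\gs1$ or $m=0$. Then $a_0\in\cA_0$, and there are $a,b\in\cA_2$ with $|b|\ls\frac12$ such that
$$v=\beta^q\big(a_0^*+a^*+(m+b^*)\log\rho\big)\quad\text{satisfies}\quad Lv\equiv\beta^q\ell^{-2}g^*.$$
If $m=0$, one can take $a,b\in\ell\cA_1$.
\end{lemma}

\begin{proof}
Let $f=\beta^q\ell^{-2}g^*$. A derivative in $y$ at fixed $w$ acts on functions of $(\xi,y)$ as $\partial_y-(\partial_y\log\ell)\,\xi\cdot\partial_\xi$. Hence $(-L')^jf=\beta^q\ell^{-2}g_j^*$ with $g_j\in\cC$. If $m=0$, then $\int g_j\,{\rm d}\xi=0$ for all $j$.

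For $|w|\ls1$, let $v_j$ be the convolution in $w\in\mathbb C$ of $\Gamma_j$ with $(-L')^jf$. Then
\begin{equation}\label{telescope}
L(v_0+\dots+v_k)=f+L'v_k.
\end{equation}
Write $\log|w-\ell\xi'|=\log\rho+R$, where
$$R=\log\frac{|\xi-\xi'|}{\sqrt{1+|\xi|^2}}=\log\frac{|1-\zeta\xi'|}{\sqrt{1+|\zeta|^2}}.$$
These two expressions show that the integral of $R$ in $\xi'$ against an element of $\cC$ is tempered on all of $\mathbb S^2$, and vanishes at $\zeta=0$. In particular this holds for $a_0$, and $v_0=\beta^q(a_0^*+m\log\rho)$. For $j\gs1$,
$$v_j=\beta^q\int|w-\ell\xi'|^{2j}\,(c_j\log\rho+c_jR+c_j')\,g_j(\xi',y)\,{\rm d}\xi'.$$
Expand the polynomial, which is homogeneous of degree $2j$ in $(w,\ell)$, and multiply by $\chi(|w|)$. We get $v_j=\beta^q(a_j^*+b_j^*\log\rho)$ on $\{|w|\ls1\}$, with $a_j,b_j\in\cA_{2j}$.

Suppose $m=0$. Every monomial other than $|w|^{2j}$ is divisible by $\ell$. The coefficient of $|w|^{2j}$ is $F=c_j\int Rg_j\,{\rm d}\xi'$, which vanishes at $\zeta=0$. So $F={\rm Re}(\zeta F_1)$ with $F_1$ tempered: use Taylor's formula near $\zeta=0$, take $F_1=\xi F$ elsewhere, and patch. Since $w\zeta^*=\ell$ for $|w|\ls1$, we have $|w|^2F^*=\ell\,{\rm Re}(\bar wF_1^*)$ there. Thus in this case we can choose $a_j,b_j\in\ell\cA_{2j-1}$.

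Let $a,b$ be asymptotic sums of the $a_j,b_j$ for $j\gs1$, given by Lemma \ref{lem-sum}. If $m=0$, sum $a_j/\ell$ and $b_j/\ell$ and then multiply by $\ell$. By \eqref{telescope} and (a), on $\{|w|\ls1\}$ the derivatives of order $l$ of $Lv-f$ are $O(\beta\delta^{-A}\rho^{2k-3-l})$ for every $k\gs1$. On $\{|w|\gs1\}$ the function $v$ is small, $f=0$, and $\rho$ is bounded below. So $Lv-f$ is negligible.
\end{proof}

Choose a radial $g_\circ\in C_c^\infty(\{|\xi|<1\})$ with $m=1$. Lemma \ref{lem-linear} with $q=2$ gives a bounded function
$$\varphi^*=\beta^2(a_\circ^*+b_\circ^*\log\rho),\qquad a_\circ,b_\circ\in\cA_0,\quad b_\circ\gs\tfrac12,\qquad L\varphi^*\equiv\beta^2\ell^{-2}g_\circ^*.$$
By (b), on $\{|w|\ls2\ell\}$ it has the form
\begin{equation}\label{phicore}
\varphi^*=\beta^2\big((\Gamma_0*g_\circ)(\xi)+\log\ell+\ell^2\cdot(\text{tempered})\big).
\end{equation}
Let $J$ be a compact interval whose interior contains the closure of the range of $\varphi^*$. Our model map is
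$$U_p:\TT^n\times I\to N:=\TT^n\times I\times\mathbb S^2\times J,\qquad U_p(x,t)=(x,t,\zeta^*,\varphi^*),$$
defined at first where $y\notin K'$. The coordinate on $J$ is $\varphi$, and from now on $F^*=F\circ U_p$. Functions and tensors on $N$ may depend on $p$, but ${\rm d}$ does not act on $p$.

The purpose of the coordinate $\varphi$ is the identity
\begin{equation}\label{log}
\beta^2\log\rho=\Big(\frac{\varphi-\beta^2a_\circ}{b_\circ}\Big)^*,
\end{equation}
in which the function in brackets is tempered on $N$. Combining it with Lemma \ref{lem-linear} for $q=3$ and for $q=1$, we obtain the following.

\begin{corollary}\label{cor-linear}
Let $g\in\beta^3\cC$, or let $g\in\beta\cC$ with $\int g\,{\rm d}\xi=0$. Then there is a small function $V$ on $N$ with $LV^*\equiv\ell^{-2}g^*$.
\end{corollary}

Finally, choose a conformal metric $g_S$ on $\mathbb S^2$ and a smooth $\eta_0:\mathbb S^2\to\mathbb C=\mathbb R^2$ such that $g_S=|{\rm d}\zeta|^2$ and $\eta_0=\zeta$ on $\{|\zeta|\ls1\}$. The components of $\Delta_\xi\eta_0$ lie in $\cC$ and have integral zero, and $\Gamma_0*\Delta_\xi\eta_0=\eta_0$. Lemma \ref{lem-linear} with $q=0$, together with \eqref{log}, gives a small $\eta_1:N\to\mathbb R^2$ such that
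$$L(\eta_0+\eta_1)^*\equiv\ell^{-2}(\Delta_\xi\eta_0)^*.$$
By (b), $\eta_1^*$ is $\ell^2$ times a tempered function of $(\xi,y)$ on $\{|w|\ls2\ell\}$.

\subsection{The target metric}
For a symmetric $2$-tensor $h$ on $N$, define a $1$-form along $U=U_p$ by
\begin{equation}\label{tension}
\cT(h)_c=h_{ac}\,LU^a+\big(\partial_ah_{bc}-\tfrac12\partial_ch_{ab}\big)\,\nabla U^a\cdot\nabla U^b.
\end{equation}
If $h$ is a metric and $\tau$ is its tension field, then $\cT(h)=h(\tau(U)-\partial_tU,\cdot)$. So $U$ solves the heat flow exactly when $\cT(h)=0$. The expression \eqref{tension} is linear in $h$, and is therefore independent of coordinates for every $h$. Writing symmetric products by juxtaposition, we read off
\begin{align}
\cT(2\,{\rm d}F\,{\rm d}H)&=(LF^*)\,{\rm d}H+(LH^*)\,{\rm d}F,\label{T1}\\
\cT(2Fk)&=-|\nabla U|_k^2\,{\rm d}F\qquad\text{if }F^*=0,\label{T2}
\end{align}
where $k$ is any symmetric tensor and $|\nabla U|_k^2=k_{ab}\nabla U^a\cdot\nabla U^b$.

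The functions $H_1=e^{-t}\cos x^1$ and $H_2=e^{-t}\sin x^1$ solve the heat equation, and
\begin{equation}\label{clock}
{\rm d}t=-e^{2t}(H_1\,{\rm d}H_1+H_2\,{\rm d}H_2).
\end{equation}
Hence $h_0=|{\rm d}x|^2+{\rm d}H_1^2+{\rm d}H_2^2$ is a metric on $\TT^n\times I$, and $\cT(h_0)=0$.

\begin{proposition}\label{prop-metric}
There is a small tensor $h'$ on $N$ such that $h=h_0+g_S+{\rm d}\varphi^2+h'$ satisfies $\cT(h)=0$ for $y\notin K'$.
\end{proposition}

\begin{proof}
Let $q^1,q^2,q^3$ be the coordinates of $\mathbb S^2\subset\mathbb R^3$, and let $q^4=\varphi$. A form along $U$ is called negligible if it is a combination of ${\rm d}x^i$, ${\rm d}t$ and ${\rm d}q^k$ with negligible coefficients. Each derivative of $U$ is $O(\delta^{-A}\rho^{-A})$. So negligible terms stay negligible when multiplied by such derivatives, or by $F^*$ with $F$ tempered.

(i) \emph{The first approximation.} The tensor $k=g_S-|{\rm d}\eta_0|^2$ is supported in $\{|\xi|\ls1\}$. Put
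$$h_1=|{\rm d}(\eta_0+\eta_1)|^2+k+{\rm d}\varphi^2.$$
It differs from $g_S+{\rm d}\varphi^2$ by a small tensor. Along $U$ and for $|\xi|\ls2$, the functions $L\xi^a$ are tempered in $(\xi,y)$, and
\begin{equation}\label{gradxi}
\nabla\xi^a\cdot\nabla\xi^b=\ell^{-2}\delta^{ab}+\xi^a\xi^b|\nabla\log\ell|^2.
\end{equation}
In two dimensions, the operator $k\mapsto\sum_a(\partial_ak_{ac}-\frac12\partial_ck_{aa})$ annihilates conformal tensors, and it sends $|{\rm d}\eta_0|^2$ to $\Delta_\xi\eta_0\cdot\partial_c\eta_0$. Hence
$$\cT(k)=-\ell^{-2}\Delta_\xi\eta_0\cdot{\rm d}\eta_0+\theta_a\,{\rm d}\xi^a,\qquad\theta_a\in\cC.$$
By \eqref{T1}, it follows that $\cT(h_1)\equiv\ell^{-2}\Theta$, where
$$\Theta=\Delta_\xi\eta_0\cdot{\rm d}\eta_1+\beta^2g_\circ\,{\rm d}\varphi+\ell^2\theta_a\,{\rm d}\xi^a.$$
In the coordinates $(x,t,\xi,\varphi)$, the coefficients of $\Theta$ lie in $\beta\cC$.

(ii) \emph{The tangential error.} Pull $\Theta$ back to the domain. We use \eqref{phicore}, the size of $\eta_1^*$, and ${\rm d}\xi=\ell^{-1}{\rm d}w-\xi\,{\rm d}\log\ell$. The coefficients of ${\rm d}x'$ and ${\rm d}t$ lie in $\beta^4\cC$. The coefficient of ${\rm d}w^a$ lies in
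$$\beta\,g_\circ\,\partial_a(\Gamma_0*g_\circ)+\beta^3\cC,$$
and its first term is odd in $\xi$. By \eqref{clock}, the pull-back is therefore a finite sum $\sum_\nu f_\nu\,{\rm d}H^\nu$, where each $H^\nu$ is one of $x^1,\dots,x^n,H_1,H_2$, and each $f_\nu$ satisfies the hypothesis of Corollary \ref{cor-linear}.

Choose small $V_\nu$ with $LV_\nu^*\equiv-\ell^{-2}f_\nu^*$, and put $h_2=2\sum_\nu{\rm d}V_\nu\,{\rm d}H^\nu$. By \eqref{T1},
$$\cT(h_1+h_2)\equiv\ell^{-2}\Theta',\qquad\Theta'=\Theta-\sum_\nu f_\nu\,{\rm d}H^\nu.$$
The form $\Theta'$ has coefficients in $\beta\cC$, and its pull-back vanishes.

(iii) \emph{The normal error.} Where $|\xi|<2$, the image of $U$ is the zero set of the tempered functions
$$n^1+in^2=w-\ell\xi,\qquad n^3=\varphi-\varphi^*(\ell\xi,y).$$
So $\Theta'=\sum_j\kappa_j\,{\rm d}n^j$, where $\kappa_j\in\beta\cC$ are the coefficients of ${\rm d}w^1,{\rm d}w^2,{\rm d}\varphi$ in $\Theta'$. The tensor
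$$h_3=\frac{2\chi(|w|)\sum_j\kappa_jn^j}{2+|\xi|^2|\nabla\ell|^2}\;|{\rm d}\xi|^2$$
is small. By \eqref{T2} and \eqref{gradxi}, $\cT(h_3)=-\ell^{-2}\Theta'$. Thus $\cT(h_1+h_2+h_3)$ is negligible.

(iv) \emph{The remainder.} Let $\mu_k$ be the coefficient of ${\rm d}q^k$ in this negligible form. Regard $\mu_k$ and $(q^k)^*$ as functions on $N$ through the projection to $\TT^n\times I$. Then $F=\sum_k\mu_k\,(q^k-(q^k)^*)$ is small, and $F^*=0$. For $h_4=2F\,({\rm d}x^1)^2$, \eqref{T2} gives
$$\cT(h_4)=-\sum_k\mu_k\big({\rm d}q^k-{\rm d}(q^k)^*\big).$$
Hence $\cT(h_1+\dots+h_4)=\sum_i\omega_i\,{\rm d}x^i+\omega_t\,{\rm d}t=:\omega$, with negligible coefficients. Finally, put
$$h_5=2\sum_i\omega_i\,{\rm d}x^i\,{\rm d}t+\Big(\omega_t+\sum_i\partial_i\omega_i\Big){\rm d}t^2.$$
This tensor is small and is pulled back from $\TT^n\times I$. For such a tensor, \eqref{tension} reads $\cT(h)_c=-h_{tc}+\sum_i(\partial_ih_{ic}-\frac12\partial_ch_{ii})$. So $\cT(h_5)=-\omega$, and $h=h_0+h_1+\dots+h_5$ has the required properties.
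\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Extended by zero, $h'$ is smooth on $N\times[-1,1]^2$ and vanishes for $\sigma=0$. Fix $\sigma\ne0$ so small that $h=h_s$ is positive definite for all $s\in[-1,1]$. Embed $I$ and $J$ in circles. By a partition of unity, we obtain a smooth family of metrics on $\TT^{n+2}\times\mathbb S^2$, still denoted by $h_s$, which agree with the old ones near all the sets $U_{(s,\sigma)}(\TT^n\times[0,T])$.

Choose a smooth $\vartheta:\TT\to[-1,1]$ which vanishes to infinite order at $0$, and which is a non-zero constant $s_j$ near each point $1/j$. A sum of disjoint bumps with rapidly decreasing heights will do. Give $X=\TT\times\TT^{n+2}\times\mathbb S^2$ the metric ${\rm d}a^2+h_{\vartheta(a)}$. After multiplication by a large constant, which does not affect the flow, $X$ is $CAT(1)$. The slices $\{a=1/j\}$ are totally geodesic. So by Proposition \ref{prop-metric}, the maps
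$$u_j=\big(1/j,\,U_{(s_j,\sigma)}\big)$$
are smooth solutions on $\TT^n\times[0,T]$.

Away from $w=0$, the functions $\zeta^*$ and $\varphi^*$ are small. Extended by zero, they are therefore smooth in $(w,y)$ outside $\{0\}\times K'$. This proves (i), with $u=(0,U_{(0,\sigma)})$.

We have $\zeta^*=\infty$ at $(0,x',t)$ when $(x',t)\notin K$. On the other hand, $\zeta^*=0$ at $(w,x',t)$ when $w\ne0$ and $(x',t)\in K$. These are points of continuity of $u$. Since $K$ has empty interior, points of both kinds accumulate at every point of $\{0\}\times K$. This proves (ii).

For (iii), consider the solution constructed in Theorem \ref{main1} with initial value $u_j^0$. Before its first singular time $T^*$, it solves \eqref{flow} with locally bounded gradient, by Proposition \ref{prop-consistent}(1). Such solutions of \eqref{flow} are unique, by Gronwall's inequality for the $L^2$-norm of their difference. So it equals $u_j$ up to time $\min\{T,T^*\}$, and Theorem \ref{main1}(iv) gives $T<T^*$. Thus each $u_j$ is the restriction of a Ginzburg--Landau limit, with $E_0$ independent of $j$. Since $u_j^t\to u^t$ in $L^2$ uniformly on $[0,T]$, a diagonal sequence gives (iii).
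\end{proof}

\begin{remark}
For $n\gs3$, the same proof works with the variable $t$ deleted. Only $h_5$ changes: take $h_5=2\sum_i{\rm d}G_i\,{\rm d}x^i$, where $G_i$ has mean zero and $\Delta G_i=-\omega_i$. This equation is solvable. Indeed, when $s\sigma\ne0$ we have $\omega_i=\sum_j(\partial_j\gamma_{ij}-\frac12\partial_i\gamma_{jj})$, where $\gamma$ is the pull-back of $h_1+\dots+h_4$. So $\int\omega_i=0$, and by continuity this holds for all $p$. The new $h_5$ is smooth and vanishes for $\sigma=0$, which is all that was used.

Hence a limit of smooth harmonic maps $\TT^n\to X$ can be discontinuous exactly on $\{0\}\times K$, for any closed nowhere dense $K\subset\TT^{n-2}$. These maps have bounded energy, since $|\nabla\zeta^*|\ls C(\ell\rho^{-2}+\ell\delta^{-A}\rho^{-1})$ and $|\nabla\varphi^*|\ls C\beta^2\delta^{-A}\rho^{-1}$. So the finite $\mathcal H^{n-2}$-measure of the singular set of such a limit (\cite{Sch84}, \cite[Proposition 1.4]{Lin99}) cannot be improved to measure zero.
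\end{remark}

\appendix
\section{The summation lemma}

We prove the version of Borel's lemma used in Sect.~7.

\begin{lemma}\label{lem-sum}
Let $j_0\gs1$, and let $a_j\in\cA_j$ for $j\gs j_0$. Then there is $a\in\cA_{j_0}$ such that $|a|\ls\frac12$ and $a-\sum_{j<k}a_j\in\cA_k$ for every $k$.
\end{lemma}

\begin{proof}
Let $\chi_j=\chi\big(\rho\,(2/\delta)^{B_j}\big)$, with $B_j\gs1$ to be chosen. Writing $\chi_j$ as a function of $\log\rho+B_j\log(2/\delta)$, we find
$$|\partial_w^\alpha\partial_y^\gamma\chi_j|\ls C_{\alpha\gamma}\,B_j^{|\gamma|}\,\delta^{-2|\gamma|}\rho^{-|\alpha|}.$$
On the support of $1-\chi_j$ we have $\rho\gs(\delta/2)^{B_j}$. Hence $\chi_j$ is tempered, $\chi_ja_j\in\cA_j$, and $(1-\chi_j)a_j\in\cA_k$ for every $k$.

The derivatives of $\chi_ja_j$ of order at most $j/3$ are bounded by $C_jB_j^j\delta^{-A_j}\rho^{2j/3}$, where $C_j$ and $A_j$ do not depend on $B_j$. On the support of $\chi_j$ we have $\rho\ls2(\delta/2)^{B_j}\ls1$. So for $B_j$ large, these derivatives are bounded by $2^{-j-1}\rho^{j/3}$.

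Put $a=\sum_j\chi_ja_j$. Then $|a|\ls\frac12$. Fix $k$ and a derivative of order $l$. The terms with $j\gs3\max\{k,l\}$ contribute at most $\rho^k$ to this derivative. The finitely many other terms of $a-\sum_{j<k}a_j$ belong to $\cA_k$.
\end{proof}

\end{document}
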